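# Differential equations with discontinuous coefficients driven by fractional Brownian motion: existence and uniqueness in law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be a fractional Brownian motion with Hurst index $H>1/2$. We prove existence and uniqueness in law for the pathwise equation $dX=\sigma(X)\,dB$, in every dimension, for elliptic and possibly discontinuous $\sigma$. We assume a scale-invariant $L^1$ regularity of order $\gamma>1/H-1$ and that the jumps of $\sigma$ are small. No curl-free or commutativity condition is needed. In particular, uniqueness in law holds for every elliptic $\sigma\in C^\gamma$ in the whole Young range $\gamma>1/H-1$. We also show that pathwise uniqueness can fail for every $\gamma<1/(2H)$, as conjectured by Matsuda and Mayorcas. Finally, we prove uniqueness in law for $dX=b(X)\,dt+dB$ with $b$ bounded and measurable, for all $H\in(1/2,1)$.

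## 1. Introduction

Throughout, $H\in(1/2,1)$ and $B$ is an $m$-dimensional fractional Brownian motion (fBm). Chen, Leskelä and Viitasaari [CLV] showed that $\int f(X)\,dY$ exists pathwise for discontinuous $f$, provided that $X$ is *sufficiently variable*, meaning that it spends little time near the jumps of $f$. The natural use of such an integral is to solve

$$X_t=x_0+\int_0^t\sigma(X_u)\,dB_u,\qquad \sigma:\mathbb R^d\to\mathbb R^{d\times m}.\tag{1.1}$$

Here $X$ is the unknown, so its variability has to be proved.

### Previous results

**Discontinuous $\sigma$.** Garzón, León and Torres [GLT] and Torres and Viitasaari [TV] treated $d=m=1$ by the Lamperti transform. Hinz, Tölle and Viitasaari [HTV] treated systems in which $\sigma^{-1}$ is curl-free. In these cases $X_t$ is a function of $B_t$. On going beyond this structure, [HTV] write: "The main open problem to be settled is to prove that — under reasonable assumptions — the integral process itself will be variable."

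**Hölder $\sigma\in C^\gamma$.** Young's theory gives existence for $\gamma>1/H-1$ and uniqueness for $\gamma>1/H$; see [D, FV]. For elliptic $\sigma$, Matsuda and Mayorcas [MM], improving on [MP], proved pathwise uniqueness for $\gamma>1/(2H)$. They conjectured that it fails below $1/(2H)$, and they left open which assumptions give uniqueness in law.

**Related equations.** For additive fractional noise, generalized couplings [KS] give uniqueness in law for distributional drifts when $H\le 1/2$ [BM], and for bounded drifts when $1/2<H<(1+\sqrt5)/4$ [BLL]. Hess-Childs and Rowan [HR] proved sharp pathwise nonuniqueness for additive noise and time-dependent drifts. Han [Ha] proved uniqueness in law for the stochastic heat equation with a nondegenerate Hölder coefficient, where the noise is white in time.

### Setting

Write $\langle f\rangle_r(x)$ for the average of $f$ over the ball of centre $x$ and radius $r$. As in [HTV], we take $\sigma$ to be Borel and equal to its approximate limit wherever that limit exists. Our assumptions are:

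* **(A1)** $|\sigma(x)|\le L$ and $\sigma(x)\sigma(x)^\top\ge L^{-2}I$ for all $x$.
* **(A2)** $\langle|\sigma(\cdot+z)-\sigma|\rangle_r(x)\le L(|z|/r)^\gamma$ for all $x$ and all $|z|\le r\le1$.

For a suitable $L$, condition (A2) holds if $\sigma\in C^\gamma$. It holds with $\gamma=1$ if $\sigma\in BV_{\rm loc}$ and

$$|D\sigma|(\{y:|y-x|<r\})\le Cr^{d-1}\qquad(x\in\mathbb R^d,\ r\le1).\tag{1.2}$$

It is stable under sums and products of bounded functions. It therefore covers coefficients that are piecewise $C^\gamma$ across the boundaries of finitely many bounded Lipschitz domains. Define the jump size and the mean oscillation of $\sigma$ by

$$J(\sigma)=\lim_{r\downarrow0}\sup_{|x-y|\le r}|\sigma(x)-\sigma(y)|,\qquad \omega_r(x)=\langle|\sigma-\sigma(x)|\rangle_r(x).$$

Fix $\kappa$ with $1/H-1<\kappa<\gamma\le1$. A **solution** of (1.1) on $[0,T]$ is a pair $(X,B)$, with $B$ a two-sided fBm, such that:

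* **(S1)** For each $t$, $X|_{[0,t]}$ and $B$ are conditionally independent given $B|_{(-\infty,t]}$.
* **(S2)** Almost surely, $X\in C^\alpha$ for all $\alpha<H$, and $\int_0^T\omega_r(X_t)\,dt=O(r^\kappa)$ as $r\to0$.
* **(S3)** Equation (1.1) holds almost surely, with the pathwise integral of [Z, CLV].

Condition (S1) is the usual non-anticipation requirement. It holds when $X$ is adapted to a filtration for which $B$ is an $(\mathcal F_t)$-fBm. (A one-sided $B$ can be extended to negative times, conditionally independently of $X$.)

Condition (S2) is the variability condition, and it makes the integral meaningful. Indeed,

$$|\sigma(x)-\sigma(y)|\le\omega_r(x)+2^d\omega_{2r}(y)\qquad(|x-y|\le r),\tag{1.3}$$

so (S2) gives $\sigma(X)\in W^{\beta,1}$ for all $\beta<H\kappa$, and $H\kappa>1-H$. For $\alpha,\beta\in(0,1)$ with $\alpha+\beta>1$ and $I=[a,b]$, we have

$$\sup_{u\in I}\Big|\int_a^uf\,dg\Big|\le C[g]_\alpha\Big(|I|^{\alpha-1}\|f\|_{L^1(I)}+|I|^{\alpha+\beta-1}[f]_{\beta,1;I}\Big).\tag{1.4}$$

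Here $[g]_\alpha$ is the Hölder seminorm and $[f]_{\beta,1;I}=\iint_{I^2}|f_t-f_u||t-u|^{-1-\beta}\,du\,dt$. This is the basic bound for the integral [Z, CLV, HTV], combined with the fractional Hardy inequality and scaling.

When $\sigma\in C^\gamma$, every Young solution satisfies (S2), and our solutions are the usual weak solutions.

### Results

**Theorem 1.** *Let $1/H-1<\kappa<\gamma\le1$, $L\ge1$ and $\eta_0\in(0,1)$. There is $\varepsilon_0>0$, depending only on these numbers and on $H,d,m$, with the following property. If $\sigma$ satisfies (A1), (A2) and $J(\sigma)<\varepsilon_0$, then for all $x_0$ and $T$:*

1. *Equation (1.1) has a solution.*
2. *All solutions $(X,B)$ have the same law. It is the limit of the laws obtained by mollifying $\sigma$.*
3. *$P(|X_t-z|<r)\le C_{\sigma,T}\,(r/t^H)^{d-\eta_0}$ for all $z\in\mathbb R^d$, $r>0$ and $t\in(0,T]$.*
4. *If (1.2) holds, then $X$ is $(\kappa,1)$-variable in the sense of [HTV]. That is, almost surely $\int_0^T\!\int_U|X_t-z|^{1-d-\kappa}\,|D\sigma|(dz)\,dt<\infty$ for all bounded open $U$.*

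This solves the problem of [HTV] for fBm and this class of coefficients. Hölder functions have $J(\sigma)=0$, so we also obtain a fractional counterpart of the Stroock–Varadhan theorem, with no smallness assumption.

**Corollary.** *If $\sigma\in C^\gamma$ satisfies (A1) and $\gamma>1/H-1$, then uniqueness in law holds for the Young equation (1.1).*

Uniqueness in law cannot be improved to pathwise uniqueness.

**Theorem 2.** *For every $\gamma\in(1/H-1,\,1/(2H))$ there is a diagonal $\sigma\in C^\gamma(\mathbb R^4;\mathbb R^{4\times4})$ satisfying (A1) for which (1.1), with $x_0=0$, has two distinct, jointly non-anticipating solutions driven by the same $B$. This equation has no strong solution.*

Thus the exponent $1/(2H)$ of [MM] is sharp. Our method also removes the restriction $H<(1+\sqrt5)/4$ from the uniqueness theorem of [BLL].

**Theorem 3.** *For every $H\in(1/2,1)$ and every bounded Borel $b:\mathbb R^d\to\mathbb R^d$, all solutions of $X_t=x_0+\int_0^tb(X_u)\,du+B_t$ that satisfy (S1) have the same law.*

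**Some restriction on the jumps is necessary.** The coefficient $\sigma=1_{[0,\infty)}-1_{(-\infty,0)}$ satisfies (A1) and (A2). Suppose $X$ is a solution with $x_0=0$, and split $[0,T]$ into intervals of length $\tau$. By (S2), only $O(\tau^{\alpha\kappa-1})$ of them contain a zero of $X$. On the others, $|X|$ and $B$ have the same increments. Hence $|X|-B=O(\tau^{\alpha+\alpha\kappa-1})$ for all $\alpha<H$. So $|X|=B$, which is impossible.

We do not determine which large jumps are admissible. The results of [GLT, TV, HTV] allow large jumps under their structural assumptions, and are not contained in Theorem 1.

### Method

We build $B$ from a white noise indexed by time intervals. Each interval then carries an independent Gaussian variable that shifts $B$ across that interval and affects no later increment. This has two consequences.

First, an induction over scales proves that $X$ is locally close to a Gaussian process and, at the same time, that it is variable (§3). Second, a coupling shows that the law of the solution is almost Lipschitz in its starting point (§4). A Lindeberg replacement argument then gives uniqueness (§5).

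Sections 3 and 4 are in the spirit of the Cordes–Nirenberg perturbation method for elliptic equations. The main additional difficulty is the long memory of $B$.

## 2. The noise

Let $W$ be an $\mathbb R^m$-valued Gaussian white noise on $\{(u,v)\in\mathbb R^2:u<v\}$ with control measure $\nu=c_H(v-u)^{2H-4}\,du\,dv$. Choose $c_H$ so that

$$\nu\{u\le s,\ v>t\}=H(2H-1)(t-s)^{2H-2}\qquad(s<t).$$

Then $B_0=0$ and

$$B_t-B_s=\int\big|[s,t]\cap[u,v]\big|\,W(du\,dv)$$

define a two-sided fBm, as one sees by computing the variance. This representation comes from the infinite source Poisson model; see [KT].

Call a filtration *admissible* if, for each $t$, $W|_{\{u\le t\}}$ is $\mathcal F_t$-measurable and $W|_{\{u>t\}}$ is independent of $\mathcal F_t$. We write $E_s$, $P_s$ and $\|\cdot\|_{q|s}$ for expectation, probability and $L^q$ norm given $\mathcal F_s$.

**Lemma 2.1.** *If $(X,B)$ satisfies (S1), then on an extension of the probability space $B$ has this representation and $X$ is adapted to an admissible filtration.*

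*Proof.* Sample $W$ from its conditional law given $B$, conditionally independently of $X$. For a bounded function $f$ of $X|_{[0,t]}$,

$$E[f\mid W]=E[f\mid B]=E\big[f\mid B|_{(-\infty,t]}\big],$$

and this is a function of $W|_{\{u\le t\}}$. Hence $(X|_{[0,t]},W|_{\{u\le t\}})$ is independent of $W|_{\{u>t\}}$. ∎

**Local shifts.** For $I=[s,t]$, let

$$\zeta_I=\int_{\{s<u<v\le t\}}(v-u)\,dW.$$

This is a centred Gaussian vector with covariance $c|I|^{2H}$ times the identity. The constant $c$ is finite because $H>1/2$. Replace $\zeta_I$ by another vector $\zeta'$, keeping the part of $W$ orthogonal to $\zeta_I$. This changes $W$ only on intervals contained in $I$. It changes $B$ into

$$B+(\zeta'-\zeta_I)\varphi_I,\tag{2.1}$$

where $\varphi_I$ is deterministic, Lipschitz and nondecreasing, equal to $0$ before $s$ and to $1$ after $t$.

**Memory.** For $t\ge s$,

$$B_t-B_s=\int_0^{t-s}\mu_s(r)\,dr+B^s_t,\qquad \mu_s(r)=W\{u\le s,\ v>s+r\}.$$

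The function $\mu_s$ is $\mathcal F_s$-measurable. The process $B^s$ is centred Gaussian and independent of $\mathcal F_s$. Its increments have variances no larger than those of $B$, and $B^s_t$ has covariance $c'(t-s)^{2H}I$ with $c'>0$.

For $s<t$, put $\mu_{s,t}(r)=W\{s<u\le t,\ v>t+r\}$. This is independent of $\mathcal F_s$, and

$$\mu_t(r)=\mu_s(t-s+r)+\mu_{s,t}(r).\tag{2.2}$$

We measure the memory at scale $\tau$ by

$$\mu_s^*(r)=\sup_{r'\ge r}|\mu_s(r')|,\qquad N_s(\tau)=\Big(\tau^{1-2H}\int_0^\tau\mu_s^*(r)^2\,dr\Big)^{1/2}.$$

Define $N_{s,t}(\tau)$ from $\mu_{s,t}$ in the same way.

**Lemma 2.2.** *The following hold with $C=C(H,m)$.*

(a) $\tau^{1-H}\mu^*_s(\tau)\le N_s(\tau)$ *and* $\int_0^\tau\mu_s^*\le\tau^HN_s(\tau)$. *Also* $N_s(\tau')\le2N_s(\tau)$ *for* $\tau/2\le\tau'\le\tau$.

(b) $N_t(\tau)\le\min\{N_s(\tau),\ \tau^{1-H}\mu_s^*(t-s)\}+N_{s,t}(\tau)$.

(c) *For $q\ge2$,* $\|N_s(\tau)\|_q\le C\sqrt q$ *and* $\|N_{s,t}(\tau)\|_q\le C\sqrt q\,\min\{1,((t-s)/\tau)^{H-1/2}\}$.

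(d) *If $N$ is $N_s$ or $N_{s,t}$, $S\subset\mathbb Z$ is finite and $0<a\le1$, then* $E\exp\big(a\sum_{i\in S}N(2^{-i})\big)\le e^{Ca|S|}$.

*Proof.* Parts (a) and (b) follow from the monotonicity of $\mu^*_s$, Cauchy–Schwarz and (2.2).

The processes $\mu_s(r)$ and $\mu_{s,t}(r)$ are Brownian motions evaluated at the decreasing times $cr^{2H-2}$ and $c(r^{2H-2}-(r+t-s)^{2H-2})$, respectively. The second expression has integral $C(t-s)^{2H-1}$ over $(0,\infty)$. The inequalities of Doob and Minkowski now give (c).

For (d), let $\mu$ be either process and set

$$\xi_j=2^{-j(1-H)}\sup_{2^{-j-1}\le r\le2^{-j}}|\mu(r)-\mu(2^{-j})|,\qquad j\in\mathbb Z.$$

These variables are independent and uniformly sub-Gaussian. Since $\mu^*(r)\le\sum_j2^{j(1-H)}\xi_j1_{\{r\le2^{-j}\}}$, we get $N(2^{-i})\le\sum_j2^{-c|i-j|}\xi_j$ with $c=\min\{1-H,H-\frac12\}$. Thus $\sum_{i\in S}N(2^{-i})\le\sum_jc_j\xi_j$, where $0\le c_j\le C$ and $\sum_j c_j\le C|S|$. Finally, $Ee^{\lambda\xi_j}\le e^{C'\lambda}$ for $0\le\lambda\le C$. ∎

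## 3. Variability of solutions

Let $\mathcal S(\varepsilon)$ be the class of smooth $\sigma$ with bounded derivatives that satisfy (A1), (A2) and

$$|\sigma(x)-\sigma(y)|\le\varepsilon(1+|x-y|).$$

Unless indicated, constants do not depend on the derivatives of $\sigma$. Let $X$ solve $dX=\sigma(X)\,dB$ from some initial time onwards, adapted to an admissible filtration. Set

$$R_{s,t}=\sup_{u\in[s,t]}|X_u-X_s-\sigma(X_s)(B_u-B_s)|.$$

**Proposition 3.1.** *Let $\eta>0$ and $p\ge2d+1$ be such that*

$$\gamma':=\gamma(1-\eta)-\eta>1/H-1,\qquad \beta_0:=\gamma'(H-1/p)>1-H.$$

*For every $\delta\in(0,1]$ there are $\varepsilon>0$ and $C$ such that the following hold for $\sigma\in\mathcal S(\varepsilon)$, $0<\tau=t-s\le1$ and $N=N_s(\tau)$:*

$$\|R_{s,t}\|_{p|s}\le\delta\,\tau^H(1+N)^3;\tag{3.1}$$

$$E_s\langle f\rangle_r(X_t)\le Ce^N(\tau^H/r)^\eta\,\|\langle f\rangle_{\tau^H}\|_\infty^{1-\eta}\qquad(0\le f\le1,\ r\le\tau^H);\tag{3.2}$$

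$$E_s\,\omega_r(X_t)\le Ce^N(r/\tau^H)^{\gamma'}\qquad(r>0);\tag{3.3}$$

$$E_s|\sigma(X_t)-\sigma(X_u)|\le Ce^{2N}((t-u)/\tau)^{\beta_0}\qquad(s\le u\le t).\tag{3.4}$$

*Moreover, $\|X_t-X_s\|_q\le C_q\tau^H$ for every $q<\infty$.*

*Proof.* We first note that (3.1) holds for $\tau\le h$, for some $h>0$ depending on $\sigma$. Take $\varpi\in(1/H,2)$. Davie's estimate [D; FV, Ch. 10] gives $R_{s,t}\le C_\sigma\|B\|^2_{\varpi\text{-var};[s,t]}$. The variation norm is at most $\tau^HN+\|B^s\|_{\varpi\text{-var};[s,t]}$. Hence $\|R_{s,t}\|_{p|s}\le C_\sigma\tau^{2H}(1+N)^2$.

Now assume that (3.1) holds on all intervals of length at most $h\le1$. Steps 1–3 prove (3.2)–(3.4) on such intervals. Step 4 proves (3.1) on intervals of length at most $\min\{2h,1\}$. No constant will depend on $h$, so the proposition follows by iteration. The assumption implies

$$\Big\|\sup_{u\in[s,t]}|X_u-X_s|\Big\|_{p|s}\le C\tau^H(1+N)^3\qquad(\tau\le h).\tag{3.5}$$

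**Step 1: proof of (3.2).** We will choose $K\ge2$ independently of $\delta$, so we may assume $\delta\le K^{-2}$. The constants $C,C_0,C_1$ in this step do not depend on $K$.

Put $V_\ell(x)=\ell^{-d}(1+|x|/\ell)^{-d-1}$. For $\ell'\le\ell$,

$$V_\ell(x+y)\le V_\ell(x)(1+|y|/\ell)^{d+1},\qquad V_{\ell'}\le(\ell/\ell')^dV_\ell,\qquad V_\ell*V_{\ell'}\le CV_\ell.$$

Let $\tau_k=K^{-k}\tau$, $t_k=t-\tau_k$, $\ell_k=\tau_k^H$ and $N_k=N_{t_k}(\tau_k)$. Given $\mathcal F_{t_k}$, the vector

$$G=X_{t_k}+\sigma(X_{t_k})(B_{t_{k+1}}-B_{t_k})$$

is Gaussian. Its covariance is comparable to $\ell_k^2I$, and its mean is within $L\ell_kN_k$ of $X_{t_k}$. Its density is therefore at most $C(1+N_k)^{d+1}V_{\ell_k}(\cdot-X_{t_k})$.

Distinguishing whether or not $R_{t_k,t}\le\ell_{k+1}$, we obtain, for every $z$,

$$V_{\ell_{k+1}}(X_{t_{k+1}}-z)\le2^{d+1}V_{\ell_{k+1}}(G-z)+K^{d}V_{\ell_k}(X_{t_k}-z)\Big(1+\frac{|X_{t_{k+1}}-X_{t_k}|}{\ell_k}\Big)^{d+1}\Big(\frac{R_{t_k,t}}{\ell_{k+1}}\Big)^d.$$

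Use (3.1), (3.5) and $K^{2d}\delta^d\le1$. With $Q(x)=C_0(1+x)^{6d+3}$ and a suitable $C_0\ge1$, we get

$$E_{t_k}V_{\ell_{k+1}}(X_{t_{k+1}}-z)\le Q(N_k)\,V_{\ell_k}(X_{t_k}-z).$$

By (3.5), the same bound holds for $E_{t_k}V_{\ell_k}(X_t-z)$.

Choose $n$ with $\ell_{n+1}<r\le\ell_n$, so that $\langle f\rangle_r\le CK^df*V_{\ell_n}$. Put $\Pi=\prod_{k=0}^nQ(N_k)$. Successive conditioning gives

$$E_s\big[\langle f\rangle_r(X_t)/\Pi\big]\le CK^d(f*V_{\ell_0})(X_s)\le CK^d\|\langle f\rangle_{\tau^H}\|_\infty.$$

It remains to remove the weight $\Pi$. By Lemma 2.2(a,b),

$$N_{k+1}\le4K^{H-1}N_k+\xi_k,\qquad \xi_k=N_{t_k,t_{k+1}}(\tau_{k+1}).$$

The $\xi_k$ are uniformly sub-Gaussian, and independent of each other and of $\mathcal F_s$. If $4K^{H-1}\le\frac12$, then $\sum_{k\le n}N_k\le2N+2\sum_{k<n}\xi_k$. Since $Q(x)^{1/\eta}\le Ce^{x/2}$, it follows that $E_s\Pi^{1/\eta}\le C_1^{n+1}e^N$.

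Fix $K$ so large that also $K^H\ge C_1$. Then $C_1^n\le\tau^H/r$. Since $\langle f\rangle_r\le1\le\Pi$, Hölder's inequality gives

$$E_s\langle f\rangle_r(X_t)\le\big(E_s[\langle f\rangle_r(X_t)/\Pi]\big)^{1-\eta}\big(E_s\Pi^{1/\eta}\big)^\eta,$$

which proves (3.2).

**Step 2: proof of (3.3).** We may assume $r\le\tau^H$. Let $o_r(x)$ be the average of $|\sigma(y)-\sigma(y')|$ over $y,y'$ in the ball of centre $x$ and radius $r$. Then $o_r\le2^d\langle\omega_{2r}\rangle_r$. By (A2) and boundedness, $\langle\omega_{2r}\rangle_{\tau^H}\le C(r/\tau^H)^\gamma$. Applying (3.2) to $f=\omega_{2r}/(2L)$ gives

$$E_s\,o_r(X_t)\le Ce^N(r/\tau^H)^{\gamma'}.$$

Next, $|\langle\sigma\rangle_r-\langle\sigma\rangle_{r/2}|\le2^do_r$. If $\sum_{j\ge0}o_{2^{-j}r}(x)$ is finite, then $\sigma$ has an approximate limit at $x$, and this limit is $\sigma(x)$. Hence $\omega_r\le C\sum_{j\ge0}o_{2^{-j}r}$ everywhere, and (3.3) follows. This step did not use the smoothness of $\sigma$.

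**Step 3: proof of (3.4).** We may assume $0<\Delta=t-u\le\tau/2$. Put $r=\Delta^H(\tau/\Delta)^{1/p}$. Lemma 2.2 gives $N_u(\Delta)\le2N+N_{s,u}(\Delta)$. So, by (3.5),

$$P_s(|X_t-X_u|>r)\le C(1+N)^{3p}\Delta/\tau.$$

On the complementary event, use (1.3), then (3.3) at the times $u$ and $t$. Since $N_s(u-s)\le2N$ and $r/\tau^H=(\Delta/\tau)^{H-1/p}$, we obtain (3.4).

**Step 4: doubling the interval.** Let $\beta=\min\{\beta_0,2-2H\}$, so that $\beta>1-H$. We first replace the exponential in (3.4) by a power. For $s\le u<t$ with $\tau=t-s\le2h$, we claim that

$$E_s|\sigma(X_t)-\sigma(X_u)|\le C(t-u)^\beta\Big(\tau^{-\beta}+\mu_s^*(\tau/2)^{\beta/(1-H)}\Big).\tag{3.6}$$

Let $\lambda$ be the largest of the numbers $2^{-j}\tau$, $j\ge1$, for which $\lambda^{1-H}\mu_s^*(\tau/2)\le1$. It is $\mathcal F_s$-measurable, takes countably many values, and is at most $h$. By Lemma 2.2(b), $N_{t-\lambda}(\lambda)\le1+N_{s,t-\lambda}(\lambda)$. Use (3.4) on $[t-\lambda,t]$ if $t-u\le\lambda$, and the boundedness of $\sigma$ otherwise. The left side of (3.6) is then at most $C((t-u)/\lambda)^\beta$, which proves the claim.

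Now fix $[s,t]$ with $\tau\le\min\{2h,1\}$. For $n\ge1$, let $\Delta=2^{-n}\tau$, $u_i=s+i\Delta$, and

$$a_i=|\sigma(X_{u_i})-\sigma(X_{u_{i-1}})|,\qquad A_n=\sum_{i=1}^{2^n}a_i.$$

Apply (3.6) from the time $u_j$. Since $\mu^*_{u_j}$ is nonincreasing and $\beta/(1-H)\le2$,

$$E_{u_j}\sum_{i\ge j}a_i\le2L+C\Delta^\beta\sum_{i=1}^{2^n}\Big((i\Delta)^{-\beta}+\mu^*_{u_j}(i\Delta/2)^{\beta/(1-H)}\Big)\le C2^{n(1-\beta)}(1+N_{u_j}(\tau))^2.$$

We now use the Garsia–Neveu inequality

$$\|A_n\|_{q|s}\le q\Big\|\max_jE_{u_j}\sum_{i\ge j}a_i\Big\|_{q|s}.$$

To see it, put $S_j=\sum_{i\le j}a_i$ and note that $A_n^q\le q\sum_j(S_j^{q-1}-S_{j-1}^{q-1})\sum_{i\ge j}a_i$. Then condition the $j$-th term on $\mathcal F_{u_j}$ and apply Hölder's inequality.

Since $N_{u_j}(\tau)\le N+N_{s,u_j}(\tau)$, we conclude that

$$\|A_n\|_{q|s}\le C_q2^{n(1-\beta+1/q)}(1+N)^2.$$

Let $O_n$ be the largest oscillation of $B^s$ over the intervals $[u_{i-1},u_i]$. Then $\|O_n\|_q\le C_q\tau^H2^{-n(H-1/q)}$. Both bounds hold for arbitrarily large $q$. So, with $c=(H+\beta-1)/2>0$ and for every $q$,

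$$\|A_nO_n\|_{q|s}\le C_q2^{-cn}\tau^H(1+N)^2.$$

Put $D=\sup_{u\in[s,t]}|\sigma(X_u)-\sigma(X_s)|$. Bound the integral against the memory part of $B$ directly, and telescope the dyadic Riemann sums of the integral against $B^s$. This gives

$$R_{s,t}\le D\tau^HN+\sum_{n\ge1}A_nO_n.\tag{3.7}$$

We use (3.7) twice. First, $D\le2L$ gives

$$\Big\|\sup_{u\in[s,t]}|X_u-X_s|\Big\|_{q|s}\le C_q\tau^H(1+N)^2$$

for all $q$. This implies the last assertion of the proposition. As $\tau\le1$, it also gives $\|D\|_{2p|s}\le C\varepsilon(1+N)^2$. Second, since $A_n\le2^{n+1}D$,

$$\|R_{s,t}\|_{p|s}\le C\tau^H(1+N)^3\Big(\varepsilon+\sum_{n\ge1}\min\{2^n\varepsilon,2^{-cn}\}\Big).$$

For $\varepsilon$ small, independently of $h$ and $\sigma$, this is (3.1). ∎

## 4. Dependence of the law on the starting point

Let $X^{s,x}$ be the solution started from $x$ at time $s$. For pairs consisting of a path on a bounded interval and a noise path, we use the metric

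$$\operatorname{dist}\big((X,B),(Y,B')\big)=1\wedge\Big(\sup|X-Y|+\sum_{j\ge1}2^{-j}\big(1\wedge\sup_{[-j,j]}|B-B'|\big)\Big).$$

**Proposition 4.1.** *For $\theta\in(0,1)$ and $q\in[2,\infty)$ there are $\varepsilon>0$ and $\mathcal F_s$-measurable variables $\Gamma_s\ge1$, with $\sup_s\|\Gamma_s\|_q<\infty$, such that the following holds. Let $\sigma\in\mathcal S(\varepsilon)$, $T\ge s$, and let $x,y$ be $\mathcal F_s$-measurable. Then the conditional laws of $(X^{s,x}|_{[s,T]},B)$ and $(X^{s,y}|_{[s,T]},B)$ given $\mathcal F_s$ are at $1$-Wasserstein distance at most $\Gamma_s|x-y|^\theta$.*

*Proof.* Fix $\lambda\in(\theta H,H)$. Fix $\eta$ and $p$ as in Proposition 3.1, with $p$ so large that $H(1-2/p)>\lambda$. We will choose, in this order, a small $a\in(0,\frac12]$, a large integer $k$, a large $M$, a large integer $l$, and small $\delta,\varepsilon$. Constants denoted by $C$ do not depend on these choices.

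For $n\in\mathbb Z$, define

$$\Lambda_s(n)=\sum_{0\le i\le n}N_s(2^{-i}),\qquad\Psi(s,n)=2^{-\lambda n}e^{a\Lambda_s(n)}.$$

We construct $X$, started from $x$ and driven by $W$, and $Y$, started from $y$ and driven by a modified noise $W'$. The construction proceeds by moves between *states* $(s,n)$. In the state $(s,n)$, both paths have been built up to time $s$, and $|X_s-Y_s|\le2^{-nH}$. We stop if $n<k$. Otherwise we put $\tau=2^{k-n}\le1$ and make one of two moves. Each move will at least halve $\Psi$ in conditional expectation.

**Move 1: $N_s(\tau)>M$.** Go to the state $(s,n-k-1)$. This removes the term $N_s(\tau)$ from $\Lambda_s$, so $\Psi$ is multiplied by at most $2^{\lambda(k+1)}e^{-aM}$. This factor is at most $\frac12$ for $M$ large.

**Move 2: $N_s(\tau)\le M$.** Let $t=s+\tau$, $\zeta=\zeta_{[s,t]}$, $S=\sigma(X_s)$, and

$$w=S^\top(SS^\top)^{-1}(X_s-Y_s),\qquad\text{so that}\quad |w|\le L2^{-kH}\tau^H.$$

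Using a fresh uniform random variable, take a maximal coupling of the conditional laws of $\zeta+w$ and $\zeta$. This produces $\zeta'$ with the same conditional law as $\zeta$ and with

$$P_s(\zeta'\ne\zeta+w)\le C2^{-kH}.$$

Run $Y$ on $[s,t]$ with $\zeta$ replaced by $\zeta'$, and call its driver $B'$. By (2.1),

$$|X_t-Y_t|\le L|w+\zeta-\zeta'|+Z,\qquad Z=2\varepsilon|B'_t-B'_s|+R^X_{s,t}+R^Y_{s,t}.$$

Earlier modifications involve only intervals that end by time $s$. The two noises therefore have the same memory $\mu_s$. Applying (3.1) to $X$ and to $Y$ gives $\|Z\|_{p|s}\le C(\varepsilon+\delta)(1+M)^3\tau^H$. We choose $\delta$ and $\varepsilon$ so that this is at most $2^{-(2k+l)H}\tau^H$.

Let $\mathcal G$ be the event $\{|X_t-Y_t|\le2^{-(n+l)H}\}$. Then

$$P_s(\mathcal G^c)\le C2^{-kH},\qquad\|X_t-Y_t\|_{p|s}\le C\tau^H.$$

On $\mathcal G$, go to $(t,n+l)$. On $\mathcal G^c$, go to $(t,n')$, where $n'$ is the largest integer with $n'\le n-k$ and $|X_t-Y_t|\le2^{-n'H}$. Write $\Psi$ and $\Psi'$ for the old and new values.

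By Lemma 2.2(b),

$$\Lambda_t(n-k)\le\Lambda_s(n)+\Xi,\qquad\Xi=\sum_{i=0}^{n-k}N_{s,t}(2^{-i}).$$

The scales in $\Xi$ are at least $t-s$. The bounds of Lemma 2.2(c) therefore sum geometrically, and $\|e^\Xi\|_p\le C$.

On $\mathcal G^c$ we have $2^{-\lambda n'}\le\tau^\lambda(1+2|X_t-Y_t|/\tau^H)$. Hölder's inequality gives

$$E_s[\Psi'1_{\mathcal G^c}]\le C2^{k\lambda}2^{-kH(1-2/p)}\Psi,$$

which is at most $\Psi/4$ for $k$ large.

For the event $\mathcal G$, use the other bound in Lemma 2.2(b) at the scales below $\tau$. Since $\sum_{i>n-k}2^{-i(1-H)}\mu^*_s(\tau)\le CM$,

$$\Lambda_t(n+l)\le\Lambda_s(n)+\Xi+CM+\sum_{i=n-k+1}^{n+l}N_{s,t}(2^{-i}).$$

Cauchy–Schwarz and Lemma 2.2(d) give

$$E_s[\Psi'1_{\mathcal G}]\le C2^{-\lambda l}e^{CM+Ca(k+l)}\Psi.$$

If $Ca<\lambda\log2$, this is at most $\Psi/4$ for $l$ large. So $E_s\Psi'\le\Psi/2$.

The *cost* of this move is $\sup_{[s,t]}|X-Y|+|\zeta-\zeta'|$. By (3.5), its conditional expectation is at most $C'\Psi$, where $C'$ may depend on all the parameters.

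**The marginal laws.** The time of each move takes countably many values and is determined by the past, including the uniform variables already used. We adjoin these variables to $\mathcal F_s$, which keeps the filtration admissible. The estimates above then apply on each value of the state. A move leaves the conditional law of the future noise unchanged. By induction, after finitely many moves $W'$ has the same law as $W$ given the initial $\sigma$-field.

**Conclusion.** Let $s$ again denote the initial time. Let $\Psi_j$ be the value after $j$ moves, with $\Psi_j=0$ if the procedure stopped earlier. Then $E_s\Psi_j\le2^{-j}\Psi_0$. The expected total cost is therefore at most $2C'\Psi_0$. A stopping state has $\Psi\ge2^{-\lambda k}$, so the probability of ever stopping is at most $2^{\lambda k+1}\Psi_0$.

Make at most $j$ moves, and afterwards drive both paths by the increments of $B$. If the procedure has not stopped, their later distance is at most $\Psi_j$ times the Lipschitz constant of the flow over subintervals of $[s,T]$. That constant is almost surely finite because $\sigma$ is smooth, and it does not depend on $j$. Letting $j\to\infty$, we find that the Wasserstein distance is at most $C''\Psi_0$, for some $C''\ge1$.

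If $0<|x-y|\le1$, start with the largest $n$ such that $|x-y|\le2^{-nH}$. Then $C''\Psi_0\le\Gamma_s|x-y|^\theta$, where

$$\Gamma_s=2C''\sum_{n\ge0}2^{-(\lambda-\theta H)n}e^{a\Lambda_s(n)}.$$

By Lemma 2.2(d), $\sup_s\|\Gamma_s\|_q<\infty$ if $a$ is small enough. The cases $x=y$ and $|x-y|>1$ are trivial. ∎

## 5. Proof of Theorem 1

Choose $\alpha\in(\frac12,H)$, $\beta\in(1-\alpha,\alpha\kappa)$, $\theta<1$ and $q\ge 2$ such that

$$\theta(\alpha+\beta)>1+1/q.\tag{5.1}$$

This is possible because $H(1+\kappa)>1$. Choose $\eta$ such that $\gamma'>\kappa$ and $(d+1)\eta\le\eta_0$. Let $\varepsilon_0\le1/(2L)$ be small enough for Propositions 3.1 and 4.1, with $2L$ in place of $L$.

Replacing $\sigma$ by $\sigma(r_0\,\cdot)$, with $r_0\le1$, preserves (A1) and (A2). By the self-similarity of $B$, we may thus assume that $|\sigma(x)-\sigma(y)|\le\varepsilon_0$ for $|x-y|\le1$.

For $\rho\le1$, let $\sigma_\rho$ be the convolution of $\sigma$ with a standard mollifier supported in the ball of radius $\rho$. Then $|\sigma_\rho-\sigma|\le\varepsilon_0$, so $\sigma_\rho\in\mathcal S(\varepsilon_0)$ with the constant $2L$. Let $X^\rho$ solve (1.1) with the coefficient $\sigma_\rho$.

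### Existence and variability

By Proposition 3.1, the Hölder norms of $X^\rho$ of every order below $H$ have moments bounded uniformly in $\rho$. Pass to a subsequence and use Skorokhod's theorem and interpolation. The solutions and their drivers then converge in probability to a pair $(X,B)$, in all these Hölder norms on $[0,T]$.

Condition (S1) says that

$$E[f(X|_{[0,t]})\,g(B)]=E\big[f(X|_{[0,t]})\,E(g(B)\mid B|_{(-\infty,t]})\big]$$

for bounded continuous $f$ and $g$. It holds for $X^\rho$. It passes to the limit because the law of the driver is fixed, so bounded Borel functions of the driver can be approximated in $L^1$ by continuous ones, uniformly in $\rho$.

Take $s=(t-1)^+$ in (3.2) and take expectations. Since $\langle f\rangle_r$ is bounded and continuous, the limit satisfies

$$E\langle f\rangle_r(X_t)\le C(\ell/r)^\eta\|\langle f\rangle_\ell\|_\infty^{1-\eta},\qquad r\le\ell:=(t\wedge1)^H,\quad 0\le f\le 1.\tag{5.2}$$

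Taking for $f$ the indicator of the ball of centre $z$ and radius $2r$ gives assertion 3.

Step 2 of §3, applied to (5.2) and to $\sigma$ itself, gives $E\,\omega_r(X_t)\le C(r/\ell)^{\gamma'}$. Hence

$$E\sum_{j\ge0}2^{j\kappa}\int_0^T\omega_{2^{-j}}(X_t)\,dt<\infty.$$

Since $\omega_r\le2^d\omega_{r'}$ for $r\le r'\le2r$, this proves (S2).

Under (1.2), apply (5.2) to a constant multiple of $f(x)=r^{1-d}|D\sigma|(\{y:|y-x|<2r\})$. This function satisfies $\langle f\rangle_\ell\le Cr/\ell$. We get

$$E\,r^{1-d}|D\sigma|(\{y:|y-X_t|<r\})\le C(r/\ell)^{1-2\eta},$$

and for $\ell<r\le1$ the same bound follows directly from (1.2). Multiply by $r^{-\kappa}$, sum over dyadic $r\le1$, and integrate in $t$. Since $1-2\eta\ge\gamma'>\kappa$, this proves assertion 4.

It remains to check (S3). We have $|\sigma-\langle\sigma\rangle_r|\le\omega_r$, and likewise for $\sigma_\rho$. For fixed $r$, the functions $\langle\sigma_\rho\rangle_r$ converge uniformly to the continuous function $\langle\sigma\rangle_r$. Together with (3.3) and its analogue for $X$, this shows that

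$$\sigma_\rho(X^\rho)\to\sigma(X)\quad\text{in }L^1(\Omega\times[0,T]).$$

By (3.4), the sequence is bounded in $L^1(\Omega;W^{\beta',1})$ for every $\beta'<\beta_0$. By interpolation, it converges in each of these spaces. Since $\beta_0>1-H$, (1.4) lets us pass to the limit in the equation. This proves assertion 1.

### Uniqueness

Let $(X,B)$ be any solution, realized as in Lemma 2.1. Put

$$n=\lceil T\rho^{-1/\alpha}\rceil,\qquad\tau=T/n,\qquad t_k=k\tau,\qquad I_k=[t_k,t_{k+1}].$$

Then $\tau^\alpha\le\rho\le C\tau^\alpha$. Let $Z^k$ equal $X$ up to time $t_k$ and solve $dZ=\sigma_\rho(Z)\,dB$ afterwards. Thus $Z^0=X^\rho$ and $Z^n=X$. Set $\Delta_k=\sup_{I_k}|X-Z^k|$.

**Local errors.** We claim that almost surely, as $\rho\to0$,

$$\sum_{k<n}\Delta_k=O(\tau^{\alpha+\beta-1}).\tag{5.3}$$

Fix a sample path. Both $X$ and $B$ are Hölder of some order greater than $\alpha$. So, for small $\rho$, $X$ oscillates by at most $\rho$ on every $I_k$.

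The path $(Z^k_{t_k+\tau\cdot}-X_{t_k})/\rho$ solves an equation on $[0,1]$ whose coefficient is bounded in $C^1$, uniformly in $k$ and $\rho$. The $\alpha$-Hölder seminorm of its driver $B_{t_k+\tau\cdot}/\rho$ tends to zero uniformly in $k$. The standard a priori bound for Young equations therefore gives $\tau^\alpha[Z^k]_{\alpha;I_k}\le\rho$ for all $k$, once $\rho$ is small.

For $u\in I_k$ and $|y-X_{t_k}|\le\rho$, we have

$$|\sigma_\rho(y)-\sigma(X_u)|+\rho|\nabla\sigma_\rho(y)|\le C\omega_{3\rho}(X_u).$$

With $w_k=\int_{I_k}\omega_{3\rho}(X_u)\,du$, it follows that

$$\|\sigma(X)-\sigma_\rho(Z^k)\|_{L^1(I_k)}\le Cw_k,\qquad[\sigma_\rho(Z^k)]_{\beta,1;I_k}\le C\tau^{-\beta}w_k.$$

By (1.4),

$$\Delta_k\le C[B]_\alpha\big(\tau^{\alpha-1}w_k+\tau^{\alpha+\beta-1}[\sigma(X)]_{\beta,1;I_k}\big).$$

By (S2), $\sum_kw_k=O(\tau^{\alpha\kappa})$. Also $\sum_k[\sigma(X)]_{\beta,1;I_k}\le[\sigma(X)]_{\beta,1;[0,T]}<\infty$. This proves (5.3).

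**Replacement.** Let $F$ take values in $[0,1]$ and be $1$-Lipschitz for $\operatorname{dist}$. Put $F_k=F(Z^k,B)$. The paths $Z^k$ and $Z^{k+1}$ differ by at most $\Delta_k$ up to time $t_{k+1}$, and solve the same smooth equation afterwards. Proposition 4.1 gives

$$|E_{t_{k+1}}(F_{k+1}-F_k)|\le c_k:=1\wedge\big(2\Gamma_{t_{k+1}}\Delta_k^\theta\big).$$

We have $\|\max_k\Gamma_{t_k}\|_q\le Cn^{1/q}$. Hence, by (5.1) and (5.3),

$$\Sigma:=\sum_{k<n}c_k\le2\max_k\Gamma_{t_k}\cdot n^{1-\theta}\Big(\sum_k\Delta_k\Big)^\theta\longrightarrow0\quad\text{in probability}.$$

Fix $\iota>0$. Let $k^*$ be the first $k\le n$ with $\sum_{j<k}c_j>\iota$, or $n$ if there is none. Since $\{k<k^*\}\in\mathcal F_{t_k}$,

$$|E(F_{k^*}-F_0)|\le E\sum_{k<k^*}c_k\le\iota+P(\Sigma>\iota).$$

Also $|E(F_n-F_{k^*})|\le P(\Sigma>\iota)$. Therefore $EF(X^\rho,B)\to EF(X,B)$ as $\rho\to0$. The left side does not depend on the solution we started with. This proves assertion 2. ∎

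## 6. Proof of Theorem 2

We use alternating shears at scales that accumulate at time zero, in the spirit of Tsirelson's example and of [HR]. To make the coefficient autonomous, we use a planar fBm as a clock.

**The coefficient.** Write points of $\mathbb R^4$ as $(y,x^0,x^1)$ with $y\in\mathbb R^2$, and the noise as $(Y,B^0,B^1)$. Let $[n]=n\bmod2$, and put

$$s_n=2^{-n^2},\qquad t_n=2^{-n}s_n,\qquad\delta_n=2^{-n^3}.$$

All indices $n$ below are at least a large integer $n_0$. Choose smooth $\chi_n:\mathbb R^2\to[0,1]$, with $|\nabla\chi_n|\le1/\delta_n$, such that:

* $\chi_n(y)=1$ if $2^{-nH/2}\le|y|/t_n^H\le2^{nH/2}$;
* $\chi_n(y)=0$ unless $2^{-nH/2-1}<|y|/t_n^H<2^{nH/2+1}$.

Their supports are disjoint. Let $a_n(y,x)=\delta_n^\gamma\chi_n(y)\sin(x/\delta_n)$, and define

$$\sigma=\operatorname{diag}\Big(1,\ 1,\ 1+\sum_{n\text{ odd}}a_n(y,x^1),\ 1+\sum_{n\text{ even}}a_n(y,x^0)\Big).$$

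The $a_n$ are uniformly bounded in $C^\gamma$, have disjoint supports, and satisfy $|a_n|\le\frac12$. So $\sigma\in C^\gamma$ and (A1) holds. The same is true, uniformly in $M$, for the smooth coefficient $\sigma^M$ that keeps only the terms with $n\le M$.

Since $\gamma<1/(2H)$, we can fix $\alpha\in(\frac12,H)$ with

$$\gamma+(H-\tfrac12)/\alpha<1.\tag{6.1}$$

**The clock.** Cover $[1,2]$ by intervals of length $r^{1/\alpha}$. Outside an event of probability $O(r)$, $Y$ oscillates by at most $r$ on each of them. A union bound over their endpoints gives $P(\inf_{[1,2]}|Y|\le r)\le Cr^{2-1/\alpha}$. By scaling and Borel–Cantelli, there is a constant $C$ such that, almost surely,

$$t^H|\log t|^{-C}\le|Y_t|\le t^H|\log t|\quad\text{for all small }t.$$

Let $\mathcal G$ be the event that these bounds hold for all $t\le s_{n_0}$. Its probability tends to $1$ as $n_0\to\infty$. On $\mathcal G$, for every $n\ge n_0$,

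$$\chi_n(Y_t)=1\ \text{ on }[t_n,2t_n],\qquad\chi_n(Y_t)=0\ \text{ on }[0,s_{n_0}]\setminus(s_{n+1},s_n).$$

**Separation passes from one scale to the next.** Let $X$ and $\tilde X$ solve the equation with coefficient $\sigma^M$ and the same noise. Start $X$ at $0$. Start $\tilde X$ at the point whose only nonzero coordinate is $x^{[M]}=\pi\delta_M$. Put

$$D_n=X^{[n]}_{s_{n+1}}-\tilde X^{[n]}_{s_{n+1}},\qquad\mathcal A_n=\{|\sin(D_n/(2\delta_n))|\ge2^{-n}\},$$

including for $n=n_0-1$. On $\mathcal G$, the event $\mathcal A_M$ holds.

On $\mathcal G$, and during $[s_{n+1},s_n]$ with $n_0\le n\le M$, the coordinate $[n]$ of both solutions has the increments of $B^{[n]}$. Hence

$$D_{n-1}=U+\int_{s_{n+1}}^{s_n}g_t\,dB_t^{[n-1]},\qquad g_t=2\delta_n^\gamma\chi_n(Y_t)\sin\Big(\frac{D_n}{2\delta_n}\Big)\cos\Big(\frac{B_t^{[n]}+U'}{\delta_n}\Big),$$

where $U$ and $U'$ are $\mathcal F_{s_{n+1}}$-measurable.

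Let $h=\delta_n^{1/\alpha}$. Let $\mathcal G_n$ be the event on which both of the following hold:

* $B^{[n]}$ oscillates by at most $\delta_n/4$ on each subinterval of $[t_n,2t_n]$ of length $h$;
* $\big|\int_{t_n}^{3t_n/2}\exp(2iB_u^{[n]}/\delta_n)\,du\big|\le t_n/4$.

The last integral has second moment at most $Ct_n\delta_n^{1/H}$. Together with the Hölder moments of $B$, this gives $P(\mathcal G_n^c)\le2^{-n}$.

Write $\psi_t$ for the cosine in $g_t$. On $\mathcal G_n$, the mean of $\psi^2$ over $[t_n,3t_n/2]$ is at least $\frac14$, whatever the value of $U'$. For $u$ in this interval and $0<r\le h$, we also have $(r^{-1}\int_u^{u+r}\psi)^2\ge\frac12\psi_u^2-\frac1{16}$. Therefore

$$\int_{t_n}^{3t_n/2}\Big(\int_u^{u+r}\psi_t\,dt\Big)^2du\ge r^2t_n/32.$$

Condition on $\mathcal F_{s_{n+1}}$ and on all components of $W$ except the one generating $B^{[n-1]}$. This fixes $g$ and the event $\mathcal G\cap\mathcal G_n\cap\mathcal A_n$. On that event, $D_{n-1}$ is conditionally Gaussian, with variance at least

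$$c_H\int_0^h\!\int_{t_n}^{3t_n/2}\Big(\int_u^{u+r}g_t\,dt\Big)^2du\;r^{2H-4}\,dr\ \ge\ c\,4^{-n}t_n\,\delta_n^{2\gamma+(2H-1)/\alpha}\ \ge\ \delta_{n-1}^2.$$

The last inequality holds for large $n$ by (6.1), because $t_n^{-1}$ and $\delta_{n-1}/\delta_n$ are $2^{O(n^2)}$. So $D_{n-1}/\delta_{n-1}$ has a uniformly bounded conditional density modulo $2\pi$, and

$$P(\mathcal G\cap\mathcal A_n\cap\mathcal A_{n-1}^c)\le C2^{-n}.$$

Summing over $n$, we can fix $n_0$ so that $P(\mathcal A_{n_0-1})\ge\frac12$ for every $M$. In particular,

$$P\big(|X_{s_{n_0}}-\tilde X_{s_{n_0}}|\ge2^{-n_0}\delta_{n_0-1}\big)\ge\tfrac12.\tag{6.2}$$

**The limit.** The $\sigma^M$ are bounded in $C^\gamma$ and converge uniformly to $\sigma$, and $\gamma>1/H-1$. By the a priori bounds for Young equations, the laws of $(X,\tilde X,B)$ are tight in every Hölder space of order below $H$. In any limit as $M\to\infty$, both $X$ and $\tilde X$ solve (1.1) from $0$, and the pair satisfies (S1) as in §5. The event in (6.2) is closed, so the two solutions differ with probability at least $\frac12$.

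If some solution were a measurable function $\Phi(B)$, then by Theorem 1(2) every solution would equal $\Phi(B)$. So there is no strong solution. ∎

## 7. Proof of Theorem 3

Rescaling replaces $b$ by $r_0^{1/H-1}b(r_0\,\cdot)$, so we may take $\|b\|_\infty\le1$ as small as we wish. Let $b_\rho$ be the mollification of $b$. For the equation $dZ=b_\rho(Z)\,dt+dB$, the bound (3.1) with $\sigma=I$ is immediate, since $R_{s,t}\le\|b\|_\infty(t-s)$. The proof of Proposition 4.1 used the equation only through (3.1) and the existence of a Lipschitz flow. So that proposition holds here, uniformly in $\rho$, for any prescribed $\theta$ and $q$.

Let $X$ be any solution, realized as in Lemma 2.1. We first bound its conditional density by a freezing argument in the style of Fournier and Printems [FP]. Fix $u<t\le u+1$. Put $\lambda_j=2^{-j}(t-u)$ and

$$G_j=X_{t-\lambda_j}+B_t-B_{t-\lambda_j}.$$

Given $\mathcal F_{t-\lambda_{j+1}}$, the vectors $G_j$ and $G_{j+1}$ are Gaussian with covariance $c'\lambda_{j+1}^{2H}I$, and their means differ by at most $\lambda_j$. Their densities $p_j$ given $\mathcal F_u$ therefore satisfy

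$$\|p_{j+1}-p_j\|_{L^1}+\lambda_j^H\|\nabla(p_{j+1}-p_j)\|_{L^1}\le C\lambda_j^{1-H},\qquad\|\nabla p_0\|_{L^1}\le C\lambda_0^{-H}.$$

Fix $c\in(0,1/H-1)$. Since $G_j\to X_t$, summing over $j$ shows that $X_t$ has a conditional density $p$ with $\|p(\cdot+z)-p\|_{L^1}\le C(|z|/\lambda_0^H)^c$. Hence

$$|E_u(b-b_\rho)(X_t)|\le C\rho^c(t-u)^{-cH}.$$

Take a grid $t_k=k\tau$ with $\tau=T/n\le1$, and let $g(t)=\int_{t_k}^t(b-b_\rho)(X_u)\,du$ for $t\in I_k$. Expanding the square gives $E|g(t)|^2\le C\tau^2(\rho/\tau^H)^c$. Since $g$ is Lipschitz and $g(t_k)=0$, we have $\sup_{I_k}|g|^3\le C\int_{I_k}|g|^2$.

Define $Z^k$ and $\Delta_k$ as in §5. On $I_k$ we have $|X-Z^k|\le2\tau$, so $|b_\rho(X)-b_\rho(Z^k)|\le C\tau/\rho$. Therefore

$$E\Delta_k\le C\tau(\rho/\tau^H)^{c/3}+C\tau^2/\rho.$$

With $\rho=\tau^{(1+H)/2}$, this is at most $C\tau^{1+c_1}$, where $c_1=c(1-H)/6$. Choose $\theta$ and $q$ with $\theta(1+c_1)>1+1/q$. The replacement argument of §5 shows that the law of $(X,B)$ is the limit of the laws for the drifts $b_\rho$. It is therefore unique. ∎

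## References

[BLL] O. Butkovsky, C. Ling, G. Lucertini, *Weak approximation rates for SDEs driven by fractional Brownian motion with bounded drift*, arXiv:2612.16249.

[BM] O. Butkovsky, L. Mytnik, *Weak uniqueness for singular stochastic equations*, preprint (2024).

[CLV] Z. Chen, L. Leskelä, L. Viitasaari, *Pathwise Stieltjes integrals of discontinuously evaluated stochastic processes*, Stochastic Process. Appl. 129 (2019).

[D] A. M. Davie, *Differential equations driven by rough paths: an approach via discrete approximation*, Appl. Math. Res. Express (2008).

[FP] N. Fournier, J. Printems, *Absolute continuity for some one-dimensional processes*, Bernoulli 16 (2010).

[FV] P. Friz, N. Victoir, *Multidimensional Stochastic Processes as Rough Paths*, Cambridge University Press, 2010.

[GLT] J. Garzón, J. A. León, S. Torres, *Fractional stochastic differential equation with discontinuous diffusion*, arXiv:1607.06748.

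[Ha] Y. Han, *Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full Hölder regime*, arXiv:2611.07310.

[HR] E. Hess-Childs, K. Rowan, *Sharp pathwise nonuniqueness for additive SDEs*, arXiv:2604.23883.

[HTV] M. Hinz, J. M. Tölle, L. Viitasaari, *Variability of paths and differential equations with BV-coefficients*, arXiv:2003.11698.

[KS] A. Kulik, M. Scheutzow, *Well-posedness, stability and sensitivities for stochastic delay equations: a generalized coupling approach*, Ann. Probab. 48 (2020).

[KT] I. Kaj, M. S. Taqqu, *Convergence to fractional Brownian motion and to the Telecom process: the integral representation approach*, Progr. Probab. 60 (2008), 383–427.

[MM] T. Matsuda, A. Mayorcas, *Pathwise uniqueness for multiplicative Young and rough differential equations driven by fractional Brownian motion*, arXiv:2312.06473.

[MP] T. Matsuda, N. Perkowski, *An extension of the stochastic sewing lemma and applications to fractional stochastic calculus*, arXiv:2206.01686.

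[TV] S. Torres, L. Viitasaari, *Stochastic differential equations with discontinuous diffusions*, arXiv:1908.03183.

[Z] M. Zähle, *Integration with respect to fractal functions and stochastic calculus I*, Probab. Theory Related Fields 111 (1998).
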